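\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bw}{{\textstyle\bigwedge}}

\begin{document}

\title{Hard Lefschetz and formality for symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Yoneda algebra of a semisimple finite dimensional module over a symplectic reflection algebra satisfies the hard Lefschetz theorem and the Hodge--Riemann relations, and that the underlying dg algebra is formal. There is no hypothesis on the group or on the parameter. It follows that the category of finite dimensional modules is described by a quiver with homogeneous quadratic relations. It also follows that the deformations of a semisimple module, with the parameter allowed to move, are the solutions of one quadratic equation.
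\end{abstract}

\maketitle

\section{Introduction}

\subsection{} This paper has two aims. The first is to show that the $\Ext$ groups between semisimple finite dimensional modules over an arbitrary symplectic reflection algebra behave like the cohomology of a compact K\"ahler manifold. The second is to use this to describe the extensions and deformations of these modules by quadratic equations.

Our starting point is the theory of unitary representations of rational Cherednik algebras, begun in \cite{EtSt} and carried out for the groups $G(r,1,n)$ in \cite{Gri}. A positive definite contravariant form is a powerful tool. In \cite{Gri} it forces the Dunkl--Opdam subalgebra to act diagonalizably, and in \cite{HuWo} it gives a Hodge decomposition that computes $\Ext$ groups (see also \cite{Ciu}). But the classification in \cite{Gri} shows that it is seldom available. For a symplectic reflection group that preserves no Lagrangian subspace, there is not even a triangular decomposition with which to define a contravariant form.

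We replace unitarity by one of its consequences, equation \eqref{harmonic} below, which makes sense for every symplectic reflection algebra. The argument has three steps. First, in Lemmas \ref{model} and \ref{EM} we compute $\Ext$ groups in a finite dimensional algebra that satisfies the Hodge--Riemann relations before passing to cohomology. Second, in Theorem \ref{existence} we solve \eqref{harmonic} for every semisimple finite dimensional module. Third, in Lemma \ref{identities} we deduce the K\"ahler identities, from which the main theorems follow.

To state them we need some notation; precise definitions are in Section \ref{background}. Let $(V,\omega)$ be a complex symplectic vector space of dimension $2n$ and let $G \subseteq \mathrm{Sp}(V)$ be a finite group. The symplectic reflection algebra $H_\kappa$ depends on a parameter $\kappa=(t,c)$ in a complex vector space $\pp$. For a finite dimensional $H_\kappa$-module $M$ and $\delta \in \pp$, let
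$$o_M(\delta) \in \Ext^2_{H_\kappa}(M,M)$$
be the obstruction to deforming $M$ to first order as the parameter moves in the direction $\delta$. These classes are central in the Yoneda algebra. We write $\omega$ for the one that corresponds to varying $t$.

\begin{theorem} \label{lefschetz thm}
Let $\kappa \in \pp$ be arbitrary, let $M$ be a semisimple finite dimensional $H_\kappa$-module, and put $X^k=\Ext^k_{H_\kappa}(M,M)$.
\begin{enumerate}
\item[(a)] For $0 \leq k \leq n$, multiplication by $\omega^{n-k}$ is an isomorphism $X^k \rightarrow X^{2n-k}$.
\item[(b)] There are a graded trace $\int:X^{2n} \rightarrow \CC$ and a degree preserving conjugate linear anti-automorphism $a \mapsto a^*$ of $X$, with $a^{**}=(-1)^k a$ on $X^k$, such that
$$\int a^* a \, \omega^{n-k}>0$$
for all $0 \leq k \leq n$ and all non-zero $a \in X^k$ with $a \, \omega^{n-k+1}=0$.
\end{enumerate}
\end{theorem}

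\begin{corollary} \label{betti}
Let $M$ and $N$ be semisimple finite dimensional $H_\kappa$-modules and put $b_k(M,N)=\dim \Ext^k_{H_\kappa}(M,N)$. Then
$$b_k(M,N)=b_k(N,M)=b_{2n-k}(M,N)$$
for all $k$, and $b_k(M,N) \leq b_{k+2}(M,N)$ for $k<n$. For odd $k$ the number $b_k(M,M)$ is even.
\end{corollary}

For example, take $G=G(r,1,n)$ with $r \geq 2$ and let $M$ be the Specht module of a rectangle, on which $V$ acts by zero. The Poincar\'e polynomial of $X$ is a Gaussian binomial coefficient, and the corollary reduces to Sylvester's theorem that its coefficients are unimodal (see \ref{rectangle}). In general $V$ acts non-trivially, and the theorem applies whether or not the numbers $b_k$ can be computed.

Our second main result says that the Yoneda algebra, together with the linear map $o_M$, determines everything near $M$.

\begin{theorem} \label{formal thm}
Let $\kappa$, $M$ and $X$ be as in Theorem \ref{lefschetz thm}.
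\begin{enumerate}
\item[(a)] The dg algebra $\mathrm{RHom}_{H_\kappa}(M,M)$ is formal.
\item[(b)] Let $R$ be a finite dimensional commutative local $\CC$-algebra with maximal ideal $\mm$, and let $\delta \in \pp \otimes \mm$. The groupoid of deformations of $M$ to an $H_{\kappa+\delta}$-module free over $R$ is equivalent to the groupoid of solutions of
$$a^2=o_M(\delta), \qquad a \in X^1 \otimes \mm,$$
with $1+X^0 \otimes \mm$ acting by conjugation.
\item[(c)] For $\delta$ in a neighborhood of $0$ in $\ker(o_M)$ there is a holomorphic family of $H_{\kappa+\delta}$-modules $M_\delta$ with $M_0=M$. It may be chosen so that $\Ext^\bullet_{H_{\kappa+\delta}}(M_\delta,M_\delta) \cong X$ as graded algebras for all such $\delta$.
\end{enumerate}
\end{theorem}

Thus a semisimple module that deforms to first order in a direction $\delta$ deforms along the line in that direction. For a simple module these directions can be read off from its $G$-character (Corollary \ref{index}).

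\begin{corollary} \label{quadratic}
Let $L_1,\dots,L_p$ be pairwise non-isomorphic simple finite dimensional $H_\kappa$-modules. The category of finite dimensional modules with composition factors among the $L_i$ is equivalent to the category of finite dimensional nilpotent representations of a quiver with homogeneous quadratic relations. It has a conjugate linear contravariant self-equivalence that fixes each $L_i$.
\end{corollary}

In particular this category has a graded lift, and it is self-dual even when $\kappa$ is not real.

Some special cases were known. For $n=1$ the algebra $H_\kappa$ is Morita equivalent to a deformed preprojective algebra \cite{CBH}. Hard Lefschetz is then a consequence of Serre duality, and formality and the quadratic local structure are general features of the $2$-Calabi--Yau situation (see \cite{CB}, \cite{BGV}, \cite{Dav}). These arguments depend on the vanishing of $\Ext^k$ for $k>2$. For the Cherednik algebras of $G(r,1,n)$ at $t=1$, formality follows from the Koszulity of category $\OO$ \cite{RSVV} and the comparison of $\Ext$ groups in \cite{Eti}. Deformations along linear subspaces of $\pp$ were constructed for particular modules over wreath products in \cite{EtMo}, by computing $\Ext^2$. We know of no published result of this kind for general $G$.

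The method comes from differential geometry. One should think of an $H_\kappa$-module as a translation invariant connection on the flat hyperk\"ahler orbifold $V/G$, as in \cite{Kro} and \cite{Sar}. The inner product comes from the Kempf--Ness argument \cite{KeNe}, \cite{Kin}. The step from one moment map equation to the overdetermined system \eqref{harmonic} is a finite dimensional form of the Siu--Sampson argument used in \cite{Cor} and \cite{Sim}. The K\"ahler identities are modeled on Verbitsky's for hyperholomorphic bundles \cite{Ver}, and the deduction of formality and quadraticity follows \cite{DGMS} and \cite{GoMi}. These ideas apply here because the curvature $\kappa$, though not a scalar, is central (Lemma \ref{central}).

We should say what is not done. We do not classify the finite dimensional modules or compute the numbers $b_k(M,N)$. The proof of Theorem \ref{existence} uses a trace and does not extend to infinite dimensional modules. The only ones we treat are the unitary modules in category $\OO$, for which the inner product is given in advance (Corollary \ref{unitary}).

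\section{Definitions and background} \label{background}

\subsection{} We identify $\bw^2 V^*$ with the alternating forms on $V$ by $(\xi \eta)(u,v)=\xi(u) \eta(v)-\xi(v) \eta(u)$. Let $S$ be the set of $s \in G$ for which $1-s$ has rank two. For $s \in S$ let $\pi_s$ be the projection of $V$ onto $\im(1-s)$ with kernel $V^s$, and put $\omega_s(u,v)=\omega(\pi_s u,\pi_s v)$. The parameter space $\pp$ consists of the elements
$$\kappa=t \, \omega \otimes 1+\sum_{s \in S} c_s \, \omega_s \otimes s \ \in \ \bw^2 V^* \otimes \CC G,$$
where $t \in \CC$ and $c:S \rightarrow \CC$ is constant on conjugacy classes. The \emph{symplectic reflection algebra} $H_\kappa$ is the quotient of $T(V) \rtimes G$ by the relations
$$uv-vu=\kappa(u,v) \quad \hbox{for $u,v \in V$.}$$
Filter it by placing $V$ in degree one and $G$ in degree zero. By Theorem 1.3 of \cite{EtGi}, the associated graded algebra is $\mathrm{Sym}(V) \rtimes G$.

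\subsection{} For a finite dimensional $G$-module $M$, put
$$E_M=\left(\bw V^* \otimes \End_\CC(M) \right)^G.$$
It is a graded algebra, with product $(\alpha \otimes x)(\beta \otimes y)=\alpha \beta \otimes xy$. Brackets of elements of a graded algebra will always be supercommutators. Each $\delta \in \pp$ defines an element $\delta_M \in E_M^2$.

\begin{lemma} \label{central}
For every $\delta \in \pp$, the element $\delta_M$ is central in $E_M$.
\end{lemma}
\begin{proof}
Let $a=\sum \alpha_i \otimes x_i \in E_M$ and $s \in S$. Invariance of $a$ gives $\sum \alpha_i \otimes s x_i=\sum s^{-1}(\alpha_i) \otimes x_i s$. The form $\omega_s$ spans the top exterior power of the two dimensional space $(V^s)^\perp \subseteq V^*$, and this space contains $s^{-1}(\xi)-\xi$ for every $\xi \in V^*$. Hence $\omega_s \, s^{-1}(\alpha)=\omega_s \alpha$ for all $\alpha \in \bw V^*$, and $\omega_s \otimes s$ commutes with $a$. So does $\omega \otimes 1$.
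\end{proof}

\subsection{} A $G$-equivariant linear map $V \rightarrow \End_\CC(M)$ is the same thing as an element $A \in E^1_M$. Since $A^2(u,v)=A(u)A(v)-A(v)A(u)$, it makes $M$ an $H_\kappa$-module exactly when
\begin{equation} \label{module eqn}
A^2=\kappa_M.
\end{equation}
Two solutions give isomorphic modules if and only if they are conjugate under the group of units of $E^0_M=\End_G(M)$. If $A$ is a solution, Lemma \ref{central} shows that $d=[A,\cdot]$ has square zero.

\begin{lemma} \label{model}
The dg algebra $(E_M,d)$ is quasi-isomorphic to $\mathrm{RHom}_{H_\kappa}(M,M)$.
\end{lemma}
\begin{proof}
Write $H=H_\kappa$ and $\overline{H}=H/\CC G$. As $\CC G$ is semisimple, the normalized bar complex $H \otimes \overline{H}^{\otimes k} \otimes M$, with tensor products over $\CC G$, is a projective resolution of $M$. So $\mathrm{RHom}_H(M,M)$ is represented by the dg algebra $C$ whose degree $k$ part consists of the $\CC G$-bimodule maps $\overline{H}^{\otimes k} \rightarrow \End_\CC(M)$, with the Hochschild differential and the cup product. Define $\rho:C \rightarrow E_M$ by
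$$\rho(f)(v_1,\dots,v_k)=\sum_{\sigma \in S_k} \mathrm{sgn}(\sigma) f(v_{\sigma(1)} \otimes \cdots \otimes v_{\sigma(k)}).$$
This map is multiplicative, by the shuffle formula for the exterior product. The inner terms of the Hochschild differential cancel after antisymmetrization, since $uv-vu$ is zero in $\overline{H}$. The two outer terms give $[A,\rho(f)]$. Thus $\rho$ is a map of dg algebras.

By the same cancellation, antisymmetrization makes $H \otimes_{\CC G} (\bw^k V \otimes M)$ a subcomplex of the bar complex, and $\rho$ is restriction to it. Filter this subcomplex by the degree in $H$ plus $k$. The associated graded complex is the Koszul complex of $\mathrm{Sym}(V)$ tensored with $M$. So the subcomplex is also a projective resolution of $M$, and $\rho$ is a quasi-isomorphism.
\end{proof}

For $a \in E^1_M$, the element $A+a$ defines an $H_{\kappa+\delta}$-module if and only if
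\begin{equation} \label{MC}
da+a^2=\delta_M.
\end{equation}
Accordingly, the first order obstruction $o_M(\delta)$ is the cohomology class of $\delta_M$.

\section{K\"ahler algebras}

\subsection{} A \emph{K\"ahler algebra} of dimension $n \geq 1$ is a finite dimensional graded algebra $E=E^0 \oplus \cdots \oplus E^{2n}$ together with a central element $\omega \in E^2$, a linear form $\int$ that vanishes in degrees less than $2n$, and a degree preserving conjugate linear map $a \mapsto a^*$, subject to the following conditions.
\begin{enumerate}
\item[(K1)] $\int ab=(-1)^{kl} \int ba$ for $a \in E^k$ and $b \in E^l$.
\item[(K2)] $(ab)^*=b^* a^*$, $\omega^*=-\omega$, $\int a^*=(-1)^n \overline{\int a}$, and $a^{**}=(-1)^k a$ for $a \in E^k$.
\item[(K3)] For $0 \leq k \leq n$, multiplication by $\omega^{n-k}$ is a bijection $E^k \rightarrow E^{2n-k}$.
\item[(K4)] For $0 \leq k \leq n$, we have $\int p^* p \, \omega^{n-k}>0$ for every non-zero element $p$ of $P^k=\{p \in E^k \ | \ p \, \omega^{n-k+1}=0 \}$.
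\end{enumerate}
We do not assume that $E$ is graded commutative. By (K2) the form $\int a^* b \, \omega^{n-k}$ on $E^k$ is Hermitian, and $*$ preserves $P^k$.

\subsection{} Assume (K1)--(K3) and let $L$ be multiplication by $\omega$. There is a unique operator $\Lambda$ of degree $-2$ such that $L \Lambda-\Lambda L$ acts on $E^k$ by $k-n$. This makes $E$ a representation of $\mathfrak{sl}_2$. Put $w=e^L e^{-\Lambda} e^L$. Then
\begin{equation} \label{weil}
w(\omega^j p)=(-1)^j \frac{j!}{(n-k-j)!} \, \omega^{n-k-j} p \quad \hbox{for $p \in P^k$ and $0 \leq j \leq n-k$.}
\end{equation}
Indeed, in the two dimensional representation with basis $v_0$, $v_1=Lv_0$ one has $w v_0=v_1$ and $w v_1=-v_0$, and \eqref{weil} follows by taking symmetric powers. Define
\begin{equation} \label{inner}
(a,b)=\int a^* \, w(b).
\end{equation}

\begin{lemma} \label{positive}
Condition (K4) holds if and only if \eqref{inner} is a positive definite Hermitian form on $E$.
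\end{lemma}
\begin{proof}
Elements of different degrees are orthogonal. Let $p \in P^k$ and $q \in P^l$ with $k+2i=l+2j$. By \eqref{weil}, $(\omega^i p,\omega^j q)$ is a multiple of $\int p^* q \, \omega^e$, where
$$e=n-l+i-j=n-k+j-i.$$
If $i>j$ then $\omega^e$ kills $q$, and if $i<j$ it kills $p^*$. If $i=j$ then
$$(\omega^j p,\omega^j q)=\frac{j!}{(n-k-j)!} \int p^* q \, \omega^{n-k}.$$
The lemma now follows from the Lefschetz decomposition.
\end{proof}

\subsection{} The group $G$ lies in a maximal compact subgroup of $\mathrm{Sp}(V)$. So there is a basis $\xi_1,\eta_1,\dots,\xi_n,\eta_n$ of $V^*$ with $\omega=\sum \eta_i \xi_i$ such that $G$ commutes with the conjugate linear map
\begin{equation} \label{star}
\xi_i^*=\eta_i, \qquad \eta_i^*=-\xi_i.
\end{equation}
Extend this map to a conjugate linear anti-automorphism of $\bw V^*$, and normalize $\int:\bw^{2n} V^* \rightarrow \CC$ by $\int \omega^n=n!$. Given a finite dimensional $G$-module $M$, choose a $G$-invariant positive definite Hermitian form on it, write $x^\dagger$ for the adjoint of $x$, and put
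$$(\alpha \otimes x)^*=\alpha^* \otimes x^\dagger, \qquad \int \alpha \otimes x=\tr(x) \int \alpha.$$

\begin{lemma} \label{EM}
With these definitions $E_M$ is a K\"ahler algebra of dimension $n$.
\end{lemma}
\begin{proof}
Conditions (K1) and (K2) are immediate. Suppose first that $n=1$. Then $\bw V^*$ has basis $1,\xi,\eta,\omega=\eta \xi$ and satisfies (K3), and
$$w(1)=\omega, \quad w(\xi)=\xi, \quad w(\eta)=\eta, \quad w(\omega)=-1.$$
It follows that this basis is orthonormal for \eqref{inner}.

In general $\bw V^*$ is the graded tensor product of $n$ such algebras, and $L$ is the sum of their Lefschetz operators. So (K3) holds, and $w$ is the tensor product of the operators $w$ of the factors. If $a_i$ and $b_i$ are basis elements of the $i$th factor, then
$$(a_1 \cdots a_n,b_1 \cdots b_n)=\int a_n^* \cdots a_1^* \, w(b_1) \cdots w(b_n)=\prod_i (a_i,b_i).$$
For the last equality, note that both sides vanish unless every $a_i^* w(b_i)$ has degree two, and such elements are central. Hence \eqref{inner} is positive definite on $\bw V^*$. On $\bw V^* \otimes \End_\CC(M)$ it is the tensor product of this form with $\tr(x^\dagger y)$. Finally, $G$ commutes with $*$ and with $\mathfrak{sl}_2$, so all of the conditions pass to the invariants.
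\end{proof}

\section{Harmonic elements}

In this section $E$ is any K\"ahler algebra of dimension $n$.

\subsection{Existence} We call $A \in E^1$ \emph{harmonic} if $A^2$ is central and
\begin{equation} \label{harmonic}
AA^*+A^*A=0.
\end{equation}
When $n=1$ and $E=E_M$ this is the real moment map equation of \cite{Kro}. For larger $n$ it is overdetermined. We will see in \ref{unitary subsection} that the contravariant form on a unitary module satisfies it.

\begin{theorem} \label{existence}
Let $A \in E^1$. Suppose that $A^2$ is central and that the orbit of $A$ under conjugation by the units of $E^0$ is closed. Then this orbit contains a harmonic element.
\end{theorem}
\begin{proof}
Conjugation does not change $A^2$, so we may assume that $(A,A)$ is minimal on the orbit. Put $B=A^*$ and $F=AB+BA$. By (K2), $F^*=-F$ and $B^2=(A^2)^*$ is central.

Let $h \in E^0$ with $h^*=h$. Since $E^1=P^1$, (K1) gives
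$$(n-1)! \, (A,[h,A])=\int B(hA-Ah) \, \omega^{n-1}=-\int hF \omega^{n-1}.$$
By (K2) this number is real. Up to a positive factor it is therefore the derivative at $\tau=0$ of the squared norm of $e^{\tau h} A e^{-\tau h}$, so it vanishes. The elements with $h^*=h$ span $E^0$ over $\CC$, whence $\int hF \omega^{n-1}=0$ for all $h \in E^0$. By (K3) we may write $F \omega^{n-1}=g \, \omega^n$ with $g \in E^0$. Taking $h=g^*$ and using (K4) gives $g=0$. Thus
$$F \omega^{n-1}=0.$$
If $n=1$ this finishes the proof.

If $n \geq 2$ it says that $F \in P^2$. By (K4) it then suffices to show that $\int F^2 \omega^{n-2}=0$. We have
$$F^2=(ABAB+BABA)+AB^2A+BA^2B.$$
By (K1), moving the first factor of $ABAB$ to the end changes the sign of the integral, so the first two terms cancel. In the same way
$$\int AB^2A \, \omega^{n-2}=-\int B^2A^2 \omega^{n-2}.$$
But $B^2$ is central, so $AB^2A=B^2A^2$ and both sides vanish. The last term is treated likewise, using that $A^2$ is central.
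\end{proof}

\subsection{The K\"ahler identities} Fix a harmonic element $A$ and put
$$d=[A,\cdot], \qquad d^c=[A^*,\cdot].$$
These are derivations of degree one that commute with $L$. Since $A$ is harmonic,
\begin{equation} \label{anticommute}
d^2=0, \qquad (d^c)^2=0, \qquad dd^c+d^cd=0.
\end{equation}
By (K1), $\int$ vanishes on the images of $d$ and $d^c$. By (K2), for $a \in E^k$ we have
\begin{equation} \label{star d}
(da)^*=-(-1)^k d^c(a^*) \quad \text{and} \quad (d^c a)^*=(-1)^k d(a^*).
\end{equation}
From now on a dagger on an operator on $E$ denotes its adjoint for \eqref{inner}.

\begin{lemma} \label{identities}
We have
$$d^\dagger=w^{-1} d^c w=[\Lambda,d^c] \quad \text{and} \quad (d^c)^\dagger=-w^{-1} d w=-[\Lambda,d].$$
The operators $d^\dagger$ and $d^c$ anticommute. The Laplacian $\Delta=dd^\dagger+d^\dagger d$ is equal to $d^c (d^c)^\dagger+(d^c)^\dagger d^c$, and it commutes with $\mathfrak{sl}_2$.
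\end{lemma}
\begin{proof}
Let $a \in E^k$ and $b \in E^{k+1}$. By \eqref{star d} and the Leibniz rule,
$$(da,b)=-(-1)^k \int d^c(a^*) \, w(b)=\int a^* \, d^c w(b)=(a,w^{-1} d^c w \, b).$$
The computation for $d^c$ is the same, with the opposite sign.

A non-zero operator $D$ of degree one that commutes with $L$ is a highest weight vector of weight one for the adjoint action of $\mathfrak{sl}_2$ on $\End_\CC(E)$. It therefore plays the role of $v_1$ in a two dimensional representation in which $v_0=[\Lambda,D]$. Since $w^{-1} v_1=v_0$, we obtain $w^{-1}Dw=[\Lambda,D]$. This proves the displayed formulas.

The remaining assertions come from \eqref{anticommute}. Applying $[\Lambda,\cdot]$ to $(d^c)^2=0$ shows that $d^\dagger$ and $d^c$ anticommute. Applying it to $dd^c+d^cd=0$ shows that the two Laplacians agree. Since $[L,d^\dagger]=d^c$, we have $[L,\Delta]=dd^c+d^cd=0$. So $\Delta$ is a highest weight vector of weight zero, and it commutes with $\Lambda$ as well.
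\end{proof}

Let $\HH=\ker(\Delta)$. Let $\Gamma$ be zero on $\HH$ and inverse to $\Delta$ on $\HH^\perp$; it commutes with $d$, $d^c$ and their adjoints. Put
$$K=\ker(d^c), \qquad I=\im(d^c), \qquad h=d^\dagger \Gamma.$$
Thus $K$ is a subalgebra of $E$ and $I$ is an ideal of $K$.

\begin{lemma} \label{ddc}
\begin{enumerate}
\item[(a)] $\ker(d)=\HH \oplus \im(d)$ and $K=\HH \oplus I$.
\item[(b)] The operators $d$ and $h$ preserve $I$, and $dh+hd=1$ on $I$.
\item[(c)] $\ker(d) \cap K=\HH \oplus \im(dd^c)$.
\item[(d)] The spaces $\HH$ and $\im(dd^c)$ are stable under $*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the Hodge decomposition of a finite dimensional complex, applied to $d$ and to $d^c$, which have the same Laplacian. For (b), both $d$ and $h$ anticommute with $d^c$, and $dh+hd$ is the projection onto $\HH^\perp \supseteq I$. By (b), a $d$-closed element of $I$ lies in $d(I)=\im(dd^c)$; together with (a) this gives (c).

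By Lemma \ref{identities}, $\HH$ consists of the $a$ for which both $a$ and $w(a)$ are killed by $d$ and $d^c$. Formula \eqref{weil} shows that $w(a)^*=(-1)^{n-k} w(a^*)$ for $a \in E^k$. Part (d) now follows from \eqref{star d}.
\end{proof}

\section{Proof of Theorem \ref{lefschetz thm}}

\subsection{} The class of K\"ahler algebras is closed under taking cohomology with respect to a harmonic element.

\begin{theorem} \label{hereditary}
Let $A$ be a harmonic element of a K\"ahler algebra $E$. Then $X=H^\bullet(E,d)$ is a K\"ahler algebra of the same dimension. Here $\omega$ and $\int$ are induced from $E$, and $*$ is defined using representatives in $\HH$. For every $a \in \ker(d) \cap K$ we have $[a]^*=[a^*]$.
\end{theorem}
\begin{proof}
The element $\omega$ is closed and $\int$ vanishes on exact elements, so both descend to $X$, and (K1) holds. The last assertion follows from parts (c) and (d) of Lemma \ref{ddc}. If $a,b \in \HH$ then $ab \in \ker(d) \cap K$, so
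$$([a][b])^*=[(ab)^*]=[b^*a^*]=[b]^*[a]^*.$$
The other identities in (K2) hold on representatives.

By Lemma \ref{identities}, $\HH$ is an $\mathfrak{sl}_2$-submodule of $E$, and the bijection $\HH \rightarrow X$ commutes with $L$. This proves (K3). It also shows that the representative in $\HH$ of a primitive class is a primitive element of $E$, which proves (K4).
\end{proof}

\subsection{} \label{choice} Let $M$ be a semisimple finite dimensional $H_\kappa$-module, given by $A \in E^1_M$. By a theorem of Artin \cite{Art}, the $\mathrm{GL}(M)$-orbit of a semisimple module is closed in the variety of all module structures on the vector space $M$. Intersect this orbit with the closed set of structures having the given action of $G$. The intersection is the orbit of $A$ under the units of $E^0_M$, which is therefore closed.

By \eqref{module eqn} and Lemma \ref{central}, $A^2$ is central. By Lemma \ref{EM} and Theorem \ref{existence}, we may replace $M$ by an isomorphic module and assume that $A$ is harmonic. Theorem \ref{lefschetz thm} now follows from Lemma \ref{model} and Theorem \ref{hereditary}.

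\subsection{Proof of Corollary \ref{betti}} Choose harmonic elements for $M$ and for $N$. Their orthogonal direct sum is a harmonic element for $M \oplus N$, and the projections onto the two summands are fixed by $*$. Hence $*$ interchanges $\Ext^k(M,N)$ and $\Ext^k(N,M)$, while multiplication by the central class $\omega$ preserves $\Ext^\bullet(M,N)$. Together with (K3) this gives the equalities and the inequality. For odd $k$, the map $*$ on $\Ext^k(M,M)$ is conjugate linear with square $-1$, so the dimension is even.

\section{Proof of Theorem \ref{formal thm}}

We take $E=E_M$ and assume, as in \ref{choice}, that $A$ is harmonic.

\subsection{Formality} Consider the maps of dg algebras
\begin{equation} \label{zigzag}
(E,d) \longleftarrow (K,d) \longrightarrow (K/I,d).
\end{equation}
By Lemma \ref{ddc}, $K$ is the direct sum of $\HH$, on which $d$ vanishes, and the acyclic complex $I$. So both maps are quasi-isomorphisms, the differential on $K/I$ is zero, and $K/I \cong X$ as graded algebras. This proves (a).

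For $\delta \in \pp$ the central element $\delta_M$ lies in $\ker(d) \cap K$, and its image in $K/I \cong X$ is $o_M(\delta)$.

\subsection{Deformations over an Artinian base} Representations of $G$ are rigid. By \eqref{MC}, the groupoid of deformations in (b) is therefore equivalent to the groupoid of solutions $a \in E^1 \otimes \mm$ of $da+a^2=\delta_M$, with $1+E^0 \otimes \mm$ acting by conjugation on $A+a$.

Let $D$ be any of the three dg algebras in \eqref{zigzag}, and write $\delta_D \in D^2$ for the central cocycle defined by $\delta \in \pp$. Form a dg Lie algebra $\widetilde{D}=D \oplus \pp$ by placing $\pp$ in degree one, letting it commute with everything, and putting $d(\delta)=-\delta_D$. The Leibniz rule holds because $\delta_D$ is central. A Maurer--Cartan element of $\widetilde{D} \otimes \mm$ is a pair $(a,\delta)$ with $da+a^2=\delta_D$, and gauge transformations do not change $\delta$.

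The maps \eqref{zigzag} extend by the identity on $\pp$, and by the five lemma the extensions are quasi-isomorphisms. By Theorem 2.4 of \cite{GoMi}, a quasi-isomorphism of non-negatively graded dg Lie algebras induces an equivalence between their groupoids of Maurer--Cartan elements with coefficients in $\mm$. These equivalences preserve $\delta$. Fixing $\delta$ proves (b).

\subsection{Convergent deformations} Let $\delta \in \ker(o_M)$, so that $\delta_M \in I$. By the implicit function theorem, for small $\delta$ the equation
$$a=h(\delta_M-a^2)$$
has a small solution $a \in I \cap E^1$ that depends holomorphically on $\delta$ and vanishes at $\delta=0$. Put $e=da+a^2-\delta_M$. We use Lemma \ref{ddc}(b) and then the centrality of $\delta_M$ to obtain
$$e=h \, d(a^2)=h\big((da)a-a(da)\big)=h(ea-ae).$$
Since $a$ is small, this forces $e=0$. By \eqref{MC}, $A+a$ defines an $H_{\kappa+\delta}$-module $M_\delta$.

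The Yoneda algebra of $M_\delta$ is the cohomology of $E$ for the differential $d_a=d+[a,\cdot]$. As $d^c a=0$, this differential anticommutes with $d^c$. It therefore preserves $K$ and $I$, and $d^c$ identifies the complex $E/K$ with $I$ up to shift and sign.

The operator $d_a h+h d_a$ on $I$ is close to the identity, hence invertible. Thus $I$ and $E/K$ are acyclic for $d_a$. Moreover $d_a(K) \subseteq I$, because $a$ lies in the ideal $I$. So \eqref{zigzag} is still a pair of quasi-isomorphisms when $d$ is replaced by $d_a$, and its right hand term is still $X$. This proves (c).

\subsection{Proof of Corollary \ref{quadratic}} Let $M=L_1 \oplus \cdots \oplus L_p$, with the orthogonal sum of harmonic elements for the $L_i$. The projections onto the summands lie in $K$, so \eqref{zigzag} is a diagram of dg algebras over $X^0=\CC^p$.

The category of iterated extensions of the $L_i$ is equivalent to the category of one-sided twisted objects, without shifts, over $\mathrm{RHom}(M,M)$. Quasi-isomorphisms over $X^0$ do not change this category (see \cite{Kel}, Section 7). We may therefore compute it using $X$ with zero differential.

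A twisted object over $X$ consists of finite dimensional vector spaces $U_1,\dots,U_p$ and a strictly triangular element
$$a \in \bigoplus_{i,j} \Ext^1(L_i,L_j) \otimes \Hom(U_i,U_j) \quad \hbox{with $a^2=0$.}$$
A morphism is a tuple of linear maps that intertwines the elements $a$. This is the category of finite dimensional nilpotent modules over the quotient of the tensor algebra of $(X^1)^\vee$ over $X^0$ by the image of the map $(X^2)^\vee \rightarrow (X^1)^\vee \otimes_{X^0} (X^1)^\vee$ dual to the product. These relations are homogeneous quadratic. The map $*$ induces a conjugate linear anti-automorphism of the quotient that fixes each vertex, and this gives the self-equivalence.

\section{Explicit results} \label{explicit}

\subsection{Deformations of simple modules} For $s,s' \in S$ put
$$m(s,s')=1-\tfrac{1}{2} \tr(\pi_s \pi_{s'}).$$
For $n \geq 2$ we then have
\begin{equation} \label{integrals}
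\int \omega_s \, \omega^{n-1}=(n-1)! \quad \text{and} \quad \int \omega_s \omega_{s'} \, \omega^{n-2}=(n-2)! \, m(s,s').
\end{equation}
To see this, write a two-form as $\alpha=\omega(\phi \, \cdot,\cdot)$. A generic $\alpha$ is $\sum z_i \eta_i \xi_i$ in a suitable symplectic basis, and each $z_i$ is a double eigenvalue of $\phi$. Hence for all $\alpha$,
$$\int \alpha \, \omega^{n-1}=\tfrac{(n-1)!}{2} \tr(\phi) \quad \text{and} \quad \int \alpha^2 \omega^{n-2}=(n-2)! \left(\tfrac{1}{4} \tr(\phi)^2-\tfrac{1}{2} \tr(\phi^2) \right).$$
Now polarize the second identity.

\begin{corollary} \label{index}
Suppose $n \geq 2$. Let $L$ be a simple finite dimensional $H_\kappa$-module and let $\chi$ be its character as a $G$-module. Then the Hermitian form
$$q_\chi(c')=\frac{n-1}{n \chi(1)} \Big| \sum_{s \in S} c'_s \chi(s) \Big|^2-\sum_{s,s' \in S} \overline{c'_s} \, c'_{s'} \, m(s,s') \, \chi(s^{-1}s')$$
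on class functions $c':S \rightarrow \CC$ is positive semi-definite. The module $L$ deforms to first order in the direction $\delta=(t',c')$ if and only if
$$q_\chi(c')=0 \quad \text{and} \quad n t' \chi(1)+\sum_{s \in S} c'_s \chi(s)=0.$$
In that case it deforms holomorphically along $\kappa+\tau \delta$ for small $\tau$, with constant Yoneda algebra.
\end{corollary}
\begin{proof}
As $X^0=\CC$, we have $X^2=\CC \omega \oplus P^2$. Put $\gamma=\sum c'_s \, \omega_s \otimes s$ and write $o_L(\gamma)=z \omega+p$ with $p \in P^2$. Multiplying by $\omega^{n-1}$ and integrating gives
$$z=\frac{1}{n \chi(1)} \sum_s c'_s \chi(s).$$
Pullback by $\pi_s$ commutes with \eqref{star}, so $\omega_s^*=-\omega_s$ and $\gamma^*=-\sum \overline{c'_s} \, \omega_s \otimes s^{-1}$. By the last assertion of Theorem \ref{hereditary},
$$\int \gamma^* \gamma \, \omega^{n-2}=-|z|^2 \, n! \, \chi(1)+\int p^* p \, \omega^{n-2}.$$
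Together with \eqref{integrals} this gives $\int p^* p \, \omega^{n-2}=(n-2)! \, q_\chi(c')$. By (K4), $q_\chi(c') \geq 0$, with equality if and only if $p=0$. Since $o_L(\delta)=(t'+z) \omega+p$, the corollary follows from Theorem \ref{formal thm}(c).
\end{proof}

\subsection{Rectangles} \label{rectangle} Let $G=G(r,1,n)$ with $r \geq 2$, acting on $V=\CC^n \oplus (\CC^n)^*$. Let $\lambda$ be a rectangle with $a$ rows and $b$ columns, where $n=ab$, and let $M=S^\lambda$ with $(\ZZ/r\ZZ)^n$ acting trivially. The $(\ZZ/r\ZZ)^n$-invariants in $\bw V^*$ are spanned by the products of distinct elements $\eta_i \xi_i$. So $E_M$ vanishes in odd degrees, and
$$E_M^{2j} \cong \End_{S_j \times S_{n-j}}(S^\lambda).$$
The restriction of $S^\lambda$ to $S_j \times S_{n-j}$ is multiplicity free, with one summand for each partition of $j$ contained in $\lambda$. In particular $E_M^2$ is a line. Hence $A=0$ solves \eqref{module eqn} for all $\kappa$ in a hyperplane; these modules appear in \cite{EtMo}. For them $X=E_M$, and
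$$\sum_j \dim(X^{2j}) \, q^j=\binom{a+b}{a}_q.$$
This is the example mentioned in the introduction.

\subsection{Unitary modules} \label{unitary subsection} Finally, let $G=W \subseteq \mathrm{U}(\mathfrak{h})$ be a complex reflection group, let $V=\mathfrak{h} \oplus \mathfrak{h}^*$, and let $t=1$. Then $H_\kappa$ is a rational Cherednik algebra. Choose an orthonormal basis $y_1,\dots,y_n$ of $\mathfrak{h}$ with dual basis $x_1,\dots,x_n$, and let $\eta_i,\xi_i \in V^*$ be the coordinates dual to $y_i,x_i$. Then $\omega=\sum \eta_i \xi_i$, and $W$ commutes with \eqref{star}.

Let $N$ be a unitary simple module in category $\OO$, so that $x_i^\dagger=y_i$ for the contravariant form. Its module structure is $A_N=A'+A''$, where $A'=\sum \xi_i \otimes x_i$ and $A''=\sum \eta_i \otimes y_i$ both have square zero. By \eqref{star} we have $A_N^*=A''-A'$, and therefore
$$A_N A_N^*+A_N^* A_N=2(A'')^2-2(A')^2=0.$$
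This is the sense in which \eqref{harmonic} generalizes unitarity. It also lets us take one of the two modules in the hard Lefschetz theorem to be infinite dimensional. For $W=G(r,1,n)$, the modules $N$ in the next corollary are those classified in \cite{Gri}.

\begin{corollary} \label{unitary}
Let $M$ be a semisimple finite dimensional module over a rational Cherednik algebra, and let $N$ be a unitary simple module in its category $\OO$. Then for $0 \leq k \leq n$, multiplication by $\omega^{n-k}$ is an isomorphism
$$\Ext^k_{H_\kappa}(M,N) \rightarrow \Ext^{2n-k}_{H_\kappa}(M,N).$$
\end{corollary}
\begin{proof}
The Euler element of $H_\kappa$ acts diagonalizably on $M$ and $N$, with finite dimensional eigenspaces. We call its eigenvalues weights, and give $\xi_i$ and $\eta_i$ the weights $-1$ and $1$.

Choose the inner product on $M$ so that the weight spaces are orthogonal. The weight zero part of $E_M$ is then a K\"ahler algebra containing the element $A_M$ that defines $M$. The orbit of $A_M$ under its degree zero units is closed. Indeed, by \ref{choice} a point of the closure defines a module isomorphic to $M$. The Euler element acts on both modules by the same operator, so every isomorphism between them has weight zero. By Theorem \ref{existence} we may therefore assume that $A_M$ is harmonic and of weight zero.

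By the Koszul resolution in the proof of Lemma \ref{model}, $\Ext^\bullet(M,N)$ is the cohomology of $(\bw V^* \otimes \Hom_\CC(M,N))^W$. The weight grading is inner, so the cohomology lies in weight zero. Let $D$ be the weight zero part of this complex. It is a finite dimensional representation of $\mathfrak{sl}_2$. For $a \in D^k$ put
$$da=A_N a-(-1)^k a A_M \quad \text{and} \quad d^c a=A_N^* a-(-1)^k a A_M^*.$$
The squares of $A_M^*$ and $A_N^*$ come from the same element of $\pp$. So the proof of Lemma \ref{central}, together with \eqref{harmonic} for $M$ and for $N$, gives \eqref{anticommute} on $D$.

For $a,b \in D$ the product $a^* w(b)$ lies in $E_M$. Thus \eqref{inner} makes sense on $D$, and it is positive definite as in Lemma \ref{EM}. The proof of Lemma \ref{identities} used only \eqref{anticommute}, \eqref{star d}, the Leibniz rule, and the vanishing of $\int$ on the images of $d$ and $d^c$, here in $E_M$. It therefore applies to $D$. Hence the kernel of the Laplacian on $D$ is an $\mathfrak{sl}_2$-submodule, and the corollary follows.
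\end{proof}

\end{document}
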